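\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[subsection]{Example}

\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\rad}{\mathrm{rad}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
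\DeclareMathOperator{\Ext}{Ext}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Curved BGG sequences in singular infinitesimal character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invariant differential operator along an edge of a singular Hasse diagram, standard or not, extends from $G/P$ to all parabolic geometries of type $(G,P)$. This holds for all semisimple $G$, all parabolic subgroups $P$ and all rational weights. The proof uses the Hodge theory of hyperplane arrangements.
\end{abstract}

\maketitle

\section{Introduction}

The resolutions of Bernstein--Gelfand--Gelfand \cite{BGG} and Lepowsky \cite{L} are dual to complexes of invariant differential operators on a flag manifold $G/P$. Their role in differential geometry comes from a theorem of \v Cap, Slov\'ak and Sou\v cek \cite{CSS}, see also \cite{CD}: all these operators extend to the curved geometries modelled on $G/P$. The construction starts from the de Rham sequence twisted by a finite dimensional $\g$-module, so it is tied to regular infinitesimal character.

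On the flat model, BGG complexes also exist in singular infinitesimal character. They were studied algebraically by Boe and Hunziker \cite{BH}. Pand\v zi\'c and Sou\v cek \cite{PS} obtained them on Grassmannians from the Penrose transform, and Mr\dj en \cite{M} did the same on Lagrangian Grassmannians. A new feature is that some of their arrows are nonstandard: they do not come from homomorphisms of true Verma modules, and they appear only as higher differentials of a spectral sequence.

Curved versions of singular operators have been found in particular situations. The translation principle gives them in conformal geometry \cite{ES} and for the Grassmannian of $3$-planes in $6$-space \cite{SS}, and tractor calculus gives powers of the CR sub-Laplacian \cite{GG}. Relative BGG sequences \cite{CS2} produce the operators along the fibers of a map $G/P\to G/P'$. The curved Casimir operator \cite{CS1} can be used when no intermediate bundle has the same Casimir eigenvalue.

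Our purpose is to prove the singular counterpart of the existence theorem of \cite{CSS}, for every parabolic geometry. The argument is uniform. It needs neither a classification of the operators on $G/P$ nor formulas for them.

We now fix the notation. Let $\g$ be a complex semisimple Lie algebra with simple roots $\alpha_i$ and Killing form $(\,,)$. For each positive root $\gamma$ we choose root vectors $e_\gamma,f_\gamma$ with $(e_\gamma,f_\gamma)=1$, and we write $e_i,f_i$ if $\gamma=\alpha_i$. The span of all $f_\gamma$ is denoted by $\n$. Let $\p=\fl\oplus\fu$ be the standard parabolic subalgebra given by a set of crossed simple roots, and let $\g=\bigoplus\g_j$ be the corresponding grading. For a $\p$-dominant weight $\lambda$, let $F_\lambda$ be the irreducible finite dimensional $\p$-module with highest weight $\lambda$. We set
\[
M(\lambda)=U(\g)\otimes_{U(\p)}F_\lambda,\qquad L(\lambda)=M(\lambda)/R(\lambda),
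\]
where $R(\lambda)$ is the maximal proper submodule. We call $\lambda$ rational if all $(\lambda,\alpha_i)$ are rational. This includes all integral weights, regular or singular.

A weight vector is singular if it is killed by all $e_i$. The space $\Sing(\lambda,\mu)$ of singular vectors of weight $\mu$ in $M(\lambda)$ equals $\Hom_\g(M(\mu),M(\lambda))$. It is also the space of invariant differential operators between the bundles on $G/P$ induced by $F_\lambda^*$ and $F_\mu^*$. The semiholonomic Verma module of Eastwood and Slov\'ak \cite{ES} is
\[
\bar M(\lambda)=\bar U\otimes_{U(\p)}F_\lambda,\qquad
\bar U=T(\g)/\langle X\otimes Y-Y\otimes X-[X,Y]:X\in\p,\ Y\in\g\rangle .
\]
An element of $\Sing(\lambda,\mu)$ is \emph{strongly invariant} if it is the image of a singular vector of $\bar M(\lambda)$. Such a lift defines a natural operator on every Cartan geometry of type $(G,P)$, which is the given operator in the flat case; see \cite{ES} and \cite[Appendix]{CD}. (For real forms, one takes the real part of the lift and averages over the components of $P$.)

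Finally, let $\le$ be the partial order generated by the relations $\nu\le\lambda$ for the composition factors $L(\nu)$ of $M(\lambda)$. The edges of the Hasse diagram are the pairs $\mu<\lambda$ with no weight strictly between them. In singular blocks this order can have fewer relations than the Bruhat order; compare the $\Ext^1$-ordering of \cite[Section 8]{BH}. For Grassmannians one gets the diagrams of \cite{PS}.

Our main result is the following.

\begin{thm}\label{main}
Let $\p$ be any parabolic subalgebra of a complex semisimple Lie algebra $\g$, and let $\lambda\ne\mu$ be rational $\p$-dominant weights.
\begin{enumerate}
\item[(a)] For every $\phi\in\Sing(\lambda,\mu)$ there is a strongly invariant $\phi'\in\Sing(\lambda,\mu)$ with $\phi-\phi'\in\n R(\lambda)$.
\item[(b)] If $\mu<\lambda$ is an edge of the Hasse diagram, then every element of $\Sing(\lambda,\mu)$ is strongly invariant.
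\end{enumerate}
In particular, every BGG complex on $G/P$ whose arrows follow the edges of the Hasse diagram extends to a sequence of natural operators on all parabolic geometries of type $(G,P)$.
\end{thm}

The space $R(\lambda)/\n R(\lambda)$ describes a minimal set of equations for the system corresponding to $L(\lambda)$. So (a) says that each of these equations which has an invariant representative also has a strongly invariant one. For instance, if $R(\lambda)$ is generated by singular vectors, then it is generated by strongly invariant ones. The theorem makes no claim about singular vectors inside $\n R(\lambda)$, and some of these have no curved analogue (Example \ref{conf}). As in the regular case, the curved sequences need not be complexes.

For the proof we replace the vector $\phi$ by a cohomology class. Schechtman and Varchenko \cite{SV} identified the weight spaces of Verma modules without Serre relations with spaces attached to discriminantal arrangements. Through the quiver $D$-modules of Khoroshkin, Schechtman and Varchenko \cite{KS,KV}, a singular vector becomes a class with compact supports on a configuration space. Lifting it amounts to moving its support off certain diagonals. The class of a vector outside $\n R(\lambda)$ has the highest possible weight in the sense of Hodge theory, and this removes all obstructions which are at least quadratic in the curvature. Weights alone do not remove the linear obstruction. To deal with it, we add one more point to the configuration and combine a second weight argument with the Casimir operator.

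The same arrangements were related to the BGG resolution for $\mathfrak{sl}(2)$ in \cite{FSV}, and their Hodge theory was applied to tensor product invariants in \cite{BBM}. We do not know of an earlier application to curved operators.

Section \ref{sec:first} contains examples and an algebraic criterion for the vanishing of the linear obstruction. In Section \ref{sec:sheaves} we translate the modules into perverse sheaves. The two weight arguments and the proof of Theorem \ref{main} are in Section \ref{sec:lifts}.

\section{Semiholonomic Verma modules and first order lifts}\label{sec:first}

We begin with two examples. The first shows that some hypothesis on $\phi$ is needed. The second shows why a comparison of Casimir eigenvalues is not enough.

\begin{ex}\label{conf}
Consider the conformally invariant operator $\Delta^k$ in dimension $2r\ge4$. If $k<r$, then the infinitesimal character is singular and the Hasse diagram consists of one edge, which is $\Delta^k$. If $k\ge r$, then $L(\lambda)$ is finite dimensional, $R(\lambda)$ is generated by the first BGG operator, and $\Delta^k$ lies in $\n R(\lambda)$. For $k>r$ this operator has no curved analogue \cite{GH}.
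\end{ex}

\begin{ex}
Let $\g=\mathfrak{sl}(8,\C)$, let $\p$ have diagonal blocks of sizes $1,3,3,1$, and take the infinitesimal character $(44432111)$. There are four $\p$-dominant weights. After adding $\rho$, the Hasse diagram, computed from Jantzen's sum formula, is
\[
\begin{matrix}
(4|431|421|1)&\rightarrow&(4|421|431|1)=\lambda+\rho\\
\downarrow&&\downarrow\\
\nu+\rho=(1|431|421|4)&\rightarrow&(1|421|431|4)=\mu+\rho .
\end{matrix}
\]
The operator from $\lambda$ to $\mu$ is nonstandard, because the map of true Verma modules factors through the one with parameter $(4|241|431|1)$. Both $\lambda-\nu$ and $\nu-\mu$ are sums of positive roots, and $F_\nu$ occurs in $\bar M(\lambda)$ between $F_\lambda$ and $F_\mu$. So no central element separates the intermediate terms. Theorem \ref{main} applies to all four arrows.
\end{ex}

From now on we fix rational weights $\lambda\neq\mu$ with $\Sing(\lambda,\mu)\ne0$. We write $M=M(\lambda)$ and denote its highest weight vector by $v$. Let $\varpi$ be the weight with $(\varpi,\alpha_i)=1$ for the crossed roots and $(\varpi,\alpha_i)=0$ for the others. Then
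\[
m=(\varpi,\lambda-\mu)
\]
is a positive integer. The Casimir operator $C$ acts on a singular vector of weight $\nu$ by $c(\nu)=(\nu,\nu+2\rho)$, so $c(\lambda)=c(\mu)$.

It is convenient to use a smaller module than $\bar M(\lambda)$. Let $\tilde\g$ be the Lie algebra with the Chevalley generators and relations of $\g$, but without the Serre relations \cite[\S1.2]{K}. The $f_i$ generate a free Lie algebra $\ff\subset\tilde\g$, and the Verma module of $\tilde\g$ with highest weight $\lambda$ is $T=U(\ff)v$. The kernel $\fr$ of $\ff\to\n$ is an ideal of $\tilde\g$. Let $\fr'$ be the ideal of $\ff$ generated by the elements of $\fr$ of degree at most one in the crossed generators. We set
\[
\hat\n=\ff/\fr',\qquad \fk=\fr/\fr',\qquad \hat M=U(\hat\n)\otimes_{U(\n\cap\fl)}F_\lambda .
\]
By Lazard elimination, $\hat\n$ is the semidirect product of $\n\cap\fl$ with the free Lie algebra on $\g_{-1}$, and $\fk$ is the kernel of the map from this free algebra to $\g$. One may think of $\fk$ as the curvature.

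The space $\hat M$ is a quotient $\tilde\g$-module of $T$, and the subspaces $\fk^j\hat M$ are submodules. Since $\hat M$ is free over $U(\fk)$, we have
\begin{equation}\label{gr}
\hat M/\fk\hat M=M,\qquad \fk\hat M/\fk^2\hat M\cong\fk/[\fk,\fk]\otimes M .
\end{equation}

\begin{lem}\label{hat}
There is a map $\hat M\to\bar M(\lambda)$ over $M$ which commutes with all $e_i$ and $f_i$. Hence the image in $M$ of a singular vector of $\hat M$ is strongly invariant.
\end{lem}

\begin{proof}
The defining relations of $\tilde\g$ hold in $\bar U$, so there is a $\tilde\g$-map $T\to\bar M(\lambda)$. In a Lie monomial of degree at most one in the crossed generators, each bracket has an argument in $\fl$. Such a monomial has the same value in $\bar U$ as in $\g$. Therefore $\fr'$ acts by zero, and the map factors through $\hat M$.
\end{proof}

Let $M^0=M(0)$, with generator $o$, and let $\sigma:M\to M^0\otimes M$ be the $\g$-map with $\sigma(v)=o\otimes v$. For $\phi\in\Sing(\lambda,\mu)$ we define a singular vector
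\[
\dot\phi=\sigma(\phi)-o\otimes\phi\ \in M^0\otimes M .
\]
If $\phi$ is the operator $D$, then $\dot\phi$ is the bilinear operator $(f,s)\mapsto D(fs)-fDs$. Let $\C[\eps]$ be the ring of dual numbers, $\eps^2=0$, and let $M_\eps=M(\lambda+\eps\varpi)$ be the generalized Verma module over this ring.

\begin{prop}\label{first}
Assume that $\dot\phi$ is the reduction modulo $\eps$ of a singular vector $w\in M^0\otimes M_\eps$ of weight $\mu+\eps\varpi$. Then $\phi$ has a preimage $\tilde\phi\in\hat M$ of weight $\mu$ such that $e_i\tilde\phi\in\fk^2\hat M$ for all $i$.
\end{prop}

\begin{proof}
Let $M^1=U(\g)\otimes_{U(\p)}\g/\p$, let $\xi:\g\to\g/\p\subset M^1$ be the projection, and let $d:M^1\to M^0$ be the $\g$-map with $d\xi(X)=Xo$. We also write $d$ for $d\otimes1$. Let $M^1_-\subset M^1$ be the submodule induced from $\xi(\g_{-1})$.

We first show that $\dot\phi=dw'$ for a singular vector $w'\in M^1_-\otimes M$ of weight $\mu$. Since $M^0\otimes M_\eps=U(\g)\otimes_{U(\p)}M_\eps$, there is a $\g$-map $h:M^0\otimes M_\eps\to M^1\otimes M_\eps$ with
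\[
h(o\otimes x)=\sum_{\gamma\in\Delta(\fu)}\xi(f_\gamma)\otimes e_\gamma x .
\]
It is dual to the Kostant codifferential. Evaluating both sides on $o\otimes x$, we obtain the usual formula for the Laplacian (cf.\ \cite{CS1}),
\[
2dh=C-c(\lambda+\eps\varpi).
\]
As $c(\mu+\eps\varpi)-c(\lambda+\eps\varpi)=-2m\eps$, it follows that $dhw=-m\eps w$.

Modulo $\eps$ we have $h\sigma=0$, because $h(o\otimes v)=0$. We also have $h(o\otimes\phi)=0$, because $\phi$ is singular. Hence $hw$ is divisible by $\eps$, say $hw=-m\eps w'$ with $w'\in M^1\otimes M$. Then $w'$ is singular and $dw'=\dot\phi$.

The module $M^1/M^1_-$ is filtered by modules $M(-\gamma)$ with $\gamma$ a positive root which is not simple, and $c(-\gamma)=(\gamma,\gamma)(1-\langle\rho,\gamma^\vee\rangle)\ne0$. So the projection of $M^1$ onto the generalized kernel of $C$ has image in $M^1_-$. Composing $d$ with this projection does not change $d$. Applying it to the first factor of $w'$, we may assume that $w'\in M^1_-\otimes M$.

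Next, the formula
\[
X(x,u)=(Xx,\ Xu+\xi(X)\otimes x),\qquad X\in\g,
\]
makes $M\oplus(M^1\otimes M)$ a $\bar U$-module. By Lemma \ref{hat} there is a $\tilde\g$-map $\pi$ from $\hat M$ to this module with $\pi(v)=(v,0)$. Its second component takes values in $M^1_-\otimes M$. An element $z\in\fk$ acts by $z(x,u)=(0,\hat\xi(z)\otimes x)$, where $\hat\xi$ is the $1$-cocycle on the free Lie algebra on $\g_{-1}$ which extends $\xi$. By the exact sequence of a free presentation \cite[VII.3]{HS}, $\hat\xi$ is an isomorphism from $\fk/[\fk,\fk]$ onto $M^1_-\cap\ker d$. In view of (\ref{gr}), $\pi$ induces an isomorphism
\begin{equation}\label{fox}
\fk\hat M/\fk^2\hat M\longrightarrow(M^1_-\cap\ker d)\otimes M .
\end{equation}

Let $\tilde\phi$ be any preimage of $\phi$ of weight $\mu$, and write $\pi(\tilde\phi)=(\phi,\tilde w)$. The map $(x,u)\mapsto o\otimes x+du$ is equivariant and sends $(v,0)$ to $\sigma(v)$, so $d\tilde w=\dot\phi=dw'$. By (\ref{fox}) we can change $\tilde\phi$ by an element of $\fk\hat M$ so that $\tilde w=w'$. Then $e_i\tilde\phi$ lies in $\fk\hat M$ and is killed by $\pi$. Using (\ref{fox}) again, we get $e_i\tilde\phi\in\fk^2\hat M$.
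\end{proof}

\section{Definition of the perverse sheaves}\label{sec:sheaves}

Write $\lambda-\mu=\sum_{a\in A}\alpha_{i(a)}$ with $A=\{1,\dots,n\}$. Let $A_\times$ be the set of those $a$ for which $\alpha_{i(a)}$ is crossed. It has $m$ elements, and we assume $1\in A_\times$. Let $\Gamma$ be the group of permutations of $A$ which preserve $i(a)$.

We fix a large integer $\kappa$. In $\C^n$ we consider the hyperplanes
\[
z_a=0\ \text{ with exponent }-\frac{(\lambda,\alpha_{i(a)})}{\kappa},\qquad
z_a=z_b\ \text{ with exponent }\frac{(\alpha_{i(a)},\alpha_{i(b)})}{\kappa}.
\]
The sum of all exponents is $(c(\mu)-c(\lambda))/2\kappa=0$. Let $\omega$ be the logarithmic $1$-form whose residues are the exponents. It defines a rank one local system $\cL$ of finite order on the complement of the arrangement. Let $j$ be the inclusion of this complement, and let $\IC=j_{!*}\cL[n]$.

A flat $y$, that is, an intersection of hyperplanes, is given by a partition of $A$ into unordered nonempty blocks $S_1,\dots,S_k$ and a possibly empty set $S_0$. On $y$, the coordinates in each block are equal and those in $S_0$ vanish. For $S\subset A$, let $\ff_S$ and $T_S$ be the parts of the free Lie algebra and of the free Verma module on symbols $f_a$, $a\in S$, in which each symbol occurs exactly once. We set
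\[
V_y=\ff_{S_1}\wedge\dots\wedge\ff_{S_k}\otimes T_{S_0},\qquad V=\bigoplus_yV_y .
\]
The space at the origin is $V_0=T_A$.

By \cite[\S5]{SV}, $V$ with the Chevalley--Eilenberg differential $\partial$ is the flag complex of the arrangement. Thus $V$ is dual to the Orlik--Solomon algebra, and $\partial$ is the transpose of contraction with the Euler field. Let $\delta$ be the transpose of multiplication by $\omega$. We call the components of $\partial$ \emph{merges} and those of $\delta$ \emph{splits}. A merge brackets two blocks, or lets a block act on $T_{S_0}$. We need the following facts.

\begin{enumerate}
\item[(V1)] The splits starting at $V_y$ involve only the exponents of the hyperplanes containing $y$. The operator $\partial\delta+\delta\partial$ is the sum of all exponents, so it is zero. A merge followed by the split back to the same flat is a scalar. A merge followed by any other split is, up to sign, a split followed by a merge, or zero.

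\item[(V2)] The largest subspace $V^{\rad}=\bigoplus V_y^{\rad}$ which is stable under merges and splits and vanishes at $y=\C^n$ is the kernel of the contravariant form. It is spanned by the products in which one factor lies in the kernel $\fr_S\subset\ff_S$ or $T^{\rad}_{S_0}\subset T_{S_0}$ of the contravariant form on that factor.

\item[(V3)] The substitution $f_a\mapsto f_{i(a)}$ identifies $V^\Gamma$ with the weight $\mu$ part of $\bigwedge\ff\otimes T$. It maps $\fr_S$ and $T_S^{\rad}$ onto the corresponding weight spaces of $\fr$ and of the maximal proper submodule of $T$.

\item[(V4)] Up to a nonzero factor, the split from $V_0$ to the flat with the single block $\{a\}$ is $x\mapsto f_a\otimes e_ax$. For $x\in V_0^\Gamma\subset T$, the image of $\delta x$ in $\n\otimes T$ is $\sum_\gamma c_\gamma f_\gamma\otimes e_\gamma x$ with nonzero constants $c_\gamma$, where $e_\gamma$ is written as a Lie polynomial in the $e_i$.
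\end{enumerate}

Here (V1) follows from the Leibniz rule for contraction, and (V2)--(V4) are proved in \cite[\S6]{SV}. Except for the statements about $V^\Gamma$, they are valid for arbitrary exponents.

A \emph{quiver} of the arrangement is a finite dimensional space graded by the flats, with merges and splits such that $\partial^2=\delta^2=0$ and $\partial\delta+\delta\partial$ preserves the grading. Khoroshkin and Varchenko \cite[\S\S3, 4]{KV}, following \cite{KS}, study an exact functor $E$ from quivers to holonomic $D$-modules. They prove that $E$ is fully faithful on non-resonant quivers. They also prove that, in the non-resonant case, it takes the flag quiver $V$ and its quotient $V/V^{\rad}$ to the $!$-extension and to the intermediate extension of the connection. The statement about the $!$-extension allows matrix exponents, in particular exponents in $\C[\eps]$.

Non-resonance is a condition on the eigenvalues of certain sums of products of a merge and a split, and it holds when these eigenvalues are small. Changing $\kappa$ only rescales the splits. So for large $\kappa$ the condition holds for all quivers below. We regard the values of $E$ as perverse sheaves, by the Riemann--Hilbert correspondence.

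\begin{lem}\label{dict}
Let $Q$ be a subquotient of $V$. Then $E$ is a bijection from the subquivers of $Q$ to the subobjects of $E(Q)$. The support of $E(Q)$ is the union of the flats $y$ with $Q_y\ne0$.
\end{lem}

\begin{proof}
By (V1), if a family of subspaces of the $Q_y$ is stable under splits, then its iterated merges span a subquiver. Let $S$ be a simple subquotient of $V$, and let $y$ be a maximal flat with $S_y\ne0$. Then $S$ is spanned by the iterated merges of any nonzero vector of $S_y$. So $S$ lives on the flats inside $y$, $\dim S_y=1$, and $S$ is the simple quotient of the flag quiver of the arrangement induced on $y$.

The definition of $E$ by generators and relations is compatible with direct image from $y$. Hence $E(S)$ is the intermediate extension of a rank one local system on an open part of $y$. It is therefore simple, with support $y$, and the claim about supports follows.

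A simple subobject of $E(Q)$ is now isomorphic to some $E(S)$, and by full faithfulness it comes from an embedding $S\to Q$. We pass to $Q/S$ and use induction on the length.
\end{proof}

The same proof applies to the deformed quiver used below, since it has the same simple subquotients. If $\cM=E(Q)$, we write $\cM_y$ for $Q_y$. (This is not a stalk.) Let $\C_0$ be the skyscraper sheaf at the origin. By full faithfulness,
\[
Z(\cM):=\Hom(\C_0,\cM)=\{x\in\cM_0:\delta x=0\}.
\]

Let $\Omega$ be the complement of some of the hyperplanes. Its inclusion $j_\Omega$ is affine, so $j_{\Omega!}$ is exact on perverse sheaves. Hence
\[
\cF(\Omega)=j_{\Omega!}(\IC|_\Omega)
\]
is a quotient of $E(V)=j_!\cL[n]$.

Suppose also that $g$ is a product of integral powers of the equations of the removed hyperplanes. Let $\Log$ be the rank two unipotent local system on $\Omega$ defined by $\log g$. Let $V_\eps$ be the quiver over $\C[\eps]$ obtained by replacing $\omega$ with $\omega-\kappa^{-1}\eps\,d\log g$. Then $E(V_\eps)=j_!(\cL\otimes\Log)[n]$.

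\begin{lem}\label{open}
Let $V^\Omega$ be the span of the spaces $V_y^{\rad}$ with $y\cap\Omega\ne\emptyset$ and of their iterated merges. Then
\[
\cF(\Omega)=E(V/V^\Omega),\qquad
j_{\Omega!}(\IC|_\Omega\otimes\Log)=E(V_\eps/V^\Omega[\eps]).
\]
\end{lem}

\begin{proof}
The splits starting at flats which meet $\Omega$ end at such flats, and they do not involve $\eps$. So $V^\Omega$ and $V^\Omega[\eps]$ are subquivers, by (V1). They are generated at the flats which meet $\Omega$, so their sheaves have no nonzero quotient supported outside $\Omega$. The kernels of the maps from $E(V)$ and $E(V_\eps)$ onto the two left hand sides have the same property, because they are $!$-extensions from $\Omega$. A subobject with this property is determined by its restriction to $\Omega$.

On $\Omega$, the sheaf $E(V^\Omega)$ equals $E(V^{\rad})$, which proves the first formula. The sheaf $E(V^\Omega[\eps])|_\Omega$ has proper support, so it is contained in $E(V^{\rad})|_\Omega\otimes\Log$. Both are extensions of $E(V^{\rad})|_\Omega$ by itself, so they are equal.
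\end{proof}

We apply this to
\[
U=\{z_a\ne0\text{ for }a\in A_\times\},\qquad
\hat U=\{z\in U:z_a\ne z_b\text{ for distinct }a,b\in A_\times\},
\]
and we write $\cF=\cF(U)$, $\hat\cF=\cF(\hat U)$. A flat meets $U$ if and only if $S_0$ contains no crossed index. It meets $\hat U$ if and only if, in addition, each block contains at most one crossed index.

By (V2) and (V3), the relations imposed by $V^U$ on $\Gamma$-invariants are therefore generated by $\fr$ and by the relations of $F_\lambda$. For $V^{\hat U}$, the ideal $\fr$ is replaced by $\fr'$. So the $\Gamma$-invariants of the quivers of $\hat\cF$, $\cF$ and $\IC$ are the weight $\mu$ parts of
\[
\textstyle\bigwedge\hat\n\otimes\hat M,\qquad\bigwedge\n\otimes M,\qquad\bigwedge\n\otimes L(\lambda),
\]
respectively. Now (V4) gives
\begin{equation}\label{Z}
Z(\cF)^\Gamma=\Sing(\lambda,\mu),\qquad
Z(\hat\cF)^\Gamma\subset\{\text{singular vectors of }\hat M\}.
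\end{equation}

Let $\cK$ be the kernel of $\cF\to\IC$; then $Z(\cK)=Z(\cF)$. We denote by $Z_-\subset Z(\cF)$ the subspace of elements which are sums of merges of elements of the quiver of $\cK$. It is $\Gamma$-stable, and
\begin{equation}\label{Zminus}
Z_-^\Gamma=\Sing(\lambda,\mu)\cap\n R(\lambda).
\end{equation}
The group $\Gamma$ will only be used on the side of quivers.

\section{Existence of the lifts}\label{sec:lifts}

By Lemma \ref{hat}, (\ref{Z}) and (\ref{Zminus}), part (a) of Theorem \ref{main} will follow if we show that $Z(\cF)^\Gamma$ is contained in the sum of $Z_-$ and the image of $Z(\hat\cF)$.

Since $\cL$ has finite order, our sheaves underlie mixed Hodge modules \cite{Sa} with coefficients in a cyclotomic field. We extend scalars to $\C$ and use the following standard properties. Morphisms of mixed Hodge structures are strict for the weight filtration $W$. Pure modules are semisimple as perverse sheaves. The functors $f^*$ and $f_!$ preserve upper bounds on weights, and $f_*$ preserves lower bounds. Spaces of homomorphisms between the underlying sheaves carry mixed Hodge structures, compatibly with composition.

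The module $\IC$ is pure of weight $n$. It is the only nonzero semisimple quotient of $j_!\cL[n]$, so the kernel of each map $\cF(\Omega)\to\IC$ has weights at most $n-1$.

Let $Y$ be the affine hyperplane $z_1=1$, so that $\{z_1\ne0\}=\C^*\times Y$. We call a mixed Hodge module \emph{conic} if it is the extension by zero from $\{z_1\ne0\}$ of the shifted pullback of a module on $Y$. The sum of the exponents is zero, so $\cL$ is a pullback. Subquotients of pullbacks are pullbacks \cite[4.2.6]{BBD}. Thus every subquotient of $j_!\cL[n]$ with zero stalks along $z_1=0$ is conic. The next lemma holds in any number of variables.

\begin{lem}\label{lift}
Let $0\to\cM'\to\cM\to\cM''\to0$ be an exact sequence of conic modules, where $\cM'$ has weights at most $k$. Let $H\to Z(\cM'')$ be a morphism of mixed Hodge structures, and let $H'\subset H$ consist of the elements whose image lifts to $Z(\cM)$. Then $H=H'+W_kH$.
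\end{lem}

\begin{proof}
For a conic module put $h^q(\cM)=H^q_c(Y,\cM|_Y[-1])$. By Artin's vanishing theorem, $h^q=0$ for $q<0$. The action of $\C^*$ contracts the whole space to the origin, so the costalk at the origin is the cohomology with compact supports. The K\"unneth formula therefore gives
\[
Z(\cM)=H^1_c(\C^*)\otimes h^0(\cM)=h^0(\cM).
\]
Hence $H'$ is the kernel of a morphism of mixed Hodge structures $H\to h^1(\cM')$. The target is $H^0_c(Y,\cM'|_Y)$, which has weights at most $k$. By strictness, $H$ and $W_kH$ have the same image.
\end{proof}

\begin{lem}\label{pure}
The largest quotient $B$ of $\cK$ supported at the origin is pure of weight $n-1$. Moreover, $W_{n-2}Z(\cF)\subset Z_-$.
\end{lem}

\begin{proof}
Let $\iota$ be the inclusion of the origin. Since $\iota^*\cF=0$, we have $B=H^0(\iota^*\cK)=H^{-1}(\iota^*\IC)$, which has weights at most $n-1$. By contraction it also equals $H^{-1}(\C^n,\IC)$, which has weights at least $n-1$. So $B$ is pure, and the morphism $Z(\cF)=Z(\cK)\to B$ vanishes on $W_{n-2}$. In terms of quivers, $B$ is the quotient of $\cK_0$ by all merges. Thus the kernel of this morphism is $Z_-$.
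\end{proof}

We first treat the obstruction which is linear in the curvature.

\begin{prop}\label{deform}
Every element of $\Sing(\lambda,\mu)$ is congruent modulo $\n R(\lambda)$ to an element of $\Sing(\lambda,\mu)$ which satisfies the assumption of Proposition \ref{first}.
\end{prop}

\begin{proof}
We add an index $0$ to $A$, with a coordinate $z_0$ and a symbol $f_0$, and we give all new hyperplanes the exponent zero. The group $\Gamma$ fixes $0$. The intermediate extension on $\C^{n+1}$ is $\IC\boxtimes\C[1]$, of weight $n+1$. Let $\Theta$ be the union of the hyperplanes $z_0=z_a$, $a\in A_\times$. With the notation of Lemma \ref{open}, applied to the larger arrangement, we have surjections
\[
\begin{matrix}
\cG'=\cF((U\times\C^*)\setminus\Theta)&\longrightarrow&\cF(U\times\C^*)\\
\downarrow&&\downarrow\\
\cG=\cF((U\times\C)\setminus\Theta)&\longrightarrow&\cF(U\times\C)=\cF\boxtimes\C[1].
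\end{matrix}
\]
Inside $U\times\C$, the divisor $\Theta$ does not meet $z_0=0$. Hence the two horizontal maps have the same kernel $\cJ$, namely the shifted restriction of $\cF\boxtimes\C[1]$ to $\Theta$. It is conic and has weights at most $n$. Since $\cF\boxtimes\C[1]$ has no nonzero subobject supported at a point, $Z(\cG)=Z(\cJ)$.

Let us compute the $\Gamma$-invariants of the quivers at the origin. Before taking quotients we have the weight $\mu$ part of $U(\ff)f_0T$. The new exponents vanish, so $f_0v$ and all $[f_a,f_0]$ lie in the kernel of the contravariant form. By Lemma \ref{open}, the relations for $\cG'$ are generated by $\fr$, by the relations of $F_\lambda$, and by $[f_i,f_0]$ for the uncrossed $i$. The map $uf_0x\mapsto u(o\otimes x)$ identifies the quotient with
\[
U(\n)\otimes_{U(\n\cap\fl)}M=M^0\otimes M ,
\]
and it respects the action of the $e_i$. For $\cG$ we add the relation $f_0v=0$, which means dividing by $\sigma(M)$. For $\cF(U\times\C^*)$ we make $f_0$ central instead, which gives the map $M^0\otimes M\to M$ induced by $M^0\to\C$. So in weight $\mu$,
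\begin{equation}\label{origin}
(\cG'_0)^\Gamma=M^0\otimes M,\qquad
\cG_0^\Gamma=(M^0\otimes M)/\sigma(M),\qquad
\cJ_0^\Gamma=R(0)\otimes M .
\end{equation}

Let $\ell$ be the $z_0$-axis, and let $\cD$ be the extension by zero of $\C_{\ell\setminus0}[1]$. Its quiver has one dimensional spaces at $\ell$ and at $0$, with a nonzero merge and a zero split. The line $Z(\cD)$ has weight $0$. Put $H=\Hom(\cD,\cG)$. Restriction to $Z(\cD)$ is a morphism of mixed Hodge structures
\[
r:H\longrightarrow Z(\cG)=Z(\cJ).
\]

The flats containing $\ell$ are those in which $\{0\}$ is a block. On these flats, the quivers of $\cG$ and of $\cF\boxtimes\C[1]$ are both obtained from the quiver of $\cF$ by exterior multiplication with $f_0$. By (V1), a map from $\cD$ to either of them is the same as a vector at $\ell$ killed by all splits. Thus $\phi\mapsto f_0\wedge\phi$ gives identifications
\[
Z(\cF)=H=\Hom(\cD,\cF\boxtimes\C[1]).
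\]
With a suitable choice of sign, $r(\phi)$ is the class of $-f_0\phi$ in $\cG_0$. For $\Gamma$-invariant $\phi$, the vector $\dot\phi$ lies in $R(0)\otimes M$ and is congruent to $-o\otimes\phi$ modulo $\sigma(M)$. So (\ref{origin}) shows that
\begin{equation}\label{rdot}
r(\phi)=\dot\phi\ \in\ \cJ_0^\Gamma\subset(\cG_0')^\Gamma .
\end{equation}

Under these identifications, $W_{n-2}H\subset Z_-$. Indeed, each map $\cD\to\cF\boxtimes\C[1]$ takes values in $\cK\boxtimes\C[1]$. The largest quotient of this sheaf supported on $\ell$ is $B\boxtimes\C[1]$. By Lemma \ref{pure}, $\Hom(\cD,B\boxtimes\C[1])=B$ is pure of weight $n-1$, so $W_{n-2}H$ maps to zero in it. On the other hand, by (V1) the space of this quotient at $\ell$ is $f_0\wedge\cK_0$ modulo merges. This proves the inclusion.

Now let $g=\prod_{a\in A_\times}z_a/z_0$. It is a unit on $U\times\C^*$, homogeneous of degree zero. The local system $\Log$ underlies the Kummer variation of mixed Hodge structure, $0\to\C(1)\to\Log\to\C\to0$. We tensor $\cJ\subset\cG'$ with $\Log$ over $U\times\C^*$ and extend by zero. This gives conic modules $\cJ_\eps\subset\cG'_\eps$ and an exact sequence
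\[
0\to\cJ(1)\to\cJ_\eps\to\cJ\to0 ,
\]
in which $\cJ(1)$ has weights at most $n-2$. Let $Z_+$ be the space of those $\phi\in Z(\cF)$ for which $r(\phi)$ lifts to $Z(\cG'_\eps)$. Lemma \ref{lift} gives
\[
Z(\cF)=Z_++W_{n-2}H=Z_++Z_- .
\]

By Lemma \ref{open}, $\cG'_\eps$ is the sheaf of the quiver of $\cG'$ with deformed exponents. In particular $Z_+$ is $\Gamma$-stable, so $\Sing(\lambda,\mu)=Z_+^\Gamma+Z_-^\Gamma$. The deformation replaces $\lambda$ by $\lambda+\eps\varpi$. It also changes the exponent of $z_0=0$, but this does not enter the action of the $e_i$. So the $\Gamma$-invariants at the origin form the weight space $\mu+\eps\varpi$ of $M^0\otimes M_\eps$.

For $\phi\in Z_+^\Gamma$ we average a lift of $r(\phi)$ over $\Gamma$. The result is a singular vector by (V4), and it reduces to $\dot\phi$ by (\ref{rdot}). Together with (\ref{Zminus}), this proves the proposition.
\end{proof}

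All remaining obstructions can be removed in a single step.

\begin{prop}\label{higher}
Assume that $\phi\in\Sing(\lambda,\mu)$ has a preimage $\tilde\phi\in\hat M$ of weight $\mu$ with $e_i\tilde\phi\in\fk^2\hat M$ for all $i$. Then $\phi$ is congruent modulo $\n R(\lambda)$ to the image of a singular vector of $\hat M$.
\end{prop}

\begin{proof}
Let $\cN$ be the kernel of $\hat\cF\to\cF$. It has proper support and weights at most $n-1$, and it is the extension by zero of its restriction to $U$. Hence
\[
\cN_2=j_{U!}(W_{n-2}\cN|_U)
\]
is a conic submodule of $\cN$ with weights at most $n-2$. Its quiver agrees with that of $W_{n-2}\cN$ at the flats which meet $U$.

We claim that $\cN_2$ contains the class of every vector
\begin{equation}\label{two}
x=x_1\wedge x_2\wedge f_{a_1}\wedge\dots\wedge f_{a_s}\otimes v,\qquad x_1\in\fr_{S_1},\quad x_2\in\fr_{S_2}.
\end{equation}
The flat of $x$ has $S_0=\emptyset$, so it meets $U$, and the class of $x$ belongs to $\cN$. The sheaf $\cN/W_{n-2}\cN$ is pure, hence semisimple. So it is enough to show that $x$ vanishes in every simple quotient $\mathcal S$ of $\cN$.

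For $k=1,2$, let $y_k$ be the flat defined only by the equations $z_a=z_b$, $a,b\in S_k$. Since $x_2$ is a combination of iterated brackets, $x$ is a combination of iterated merges of the product of $x_1$ with all $f_a$, $a\notin S_1$. That product belongs to $\cN_{y_1}$. Thus, if $x$ is nonzero in $\mathcal S$, then $\mathcal S_{y_1}\neq0$, and in the same way $\mathcal S_{y_2}\ne0$. By Lemma \ref{dict}, the support of $\mathcal S$ is then a flat containing $y_1+y_2$. But $y_1+y_2=\C^n$, because $S_1$ and $S_2$ are disjoint. Since $\cN$ has proper support, this is impossible, and the claim follows.

Consider the subspace
\[
P_2=[\fk,\fk]\otimes\hat M+\fk\otimes\fk\hat M+\hat\n\otimes\fk^2\hat M\ \subset\ \hat\n\otimes\hat M .
\]
By (V3), its weight $\mu$ part is spanned by $\Gamma$-averages of iterated merges of vectors (\ref{two}). So this part is contained in the quiver of $\cN_2$.

We now regard $\tilde\phi$ as an element of $\hat\cF_0^\Gamma$. All $e_\gamma\tilde\phi$ lie in $\fk^2\hat M$, so by (V4),
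\[
\delta\tilde\phi\in P_1=\fk\otimes\hat M+\hat\n\otimes\fk^2\hat M .
\]
The space $P_1/P_2$ is a quotient of $\fk/[\fk,\fk]\otimes M$. By (\ref{gr}), $\partial$ therefore induces an isomorphism $P_1/P_2\to\fk\hat M/\fk^2\hat M$. By (V1) we have $\partial\delta\tilde\phi=0$, and hence $\delta\tilde\phi\in P_2$. This means that $\tilde\phi$ defines an element of $Z(\hat\cF/\cN_2)$.

We apply Lemma \ref{lift} to the sequence $0\to\cN_2\to\hat\cF\to\hat\cF/\cN_2\to0$, with $H=Z(\hat\cF/\cN_2)$ and $k=n-2$. It shows that the class of $\tilde\phi$ comes from some $\psi\in Z(\hat\cF)$, up to an element of $W_{n-2}H$. Projecting to $\cF$ and using Lemma \ref{pure}, we see that $\phi$ differs from the image of $\psi$ by an element of $Z_-$. Since $\phi$ is $\Gamma$-invariant and $Z_-$ is $\Gamma$-stable, we may replace $\psi$ by its average. The statement now follows from (\ref{Z}) and (\ref{Zminus}).
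\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) follows from Propositions \ref{deform}, \ref{first} and \ref{higher} and Lemma \ref{hat}, applied in this order.

For (b) it is enough to show that $\Sing(\lambda,\mu)\cap\n R(\lambda)=0$ when $\mu<\lambda$ is an edge. Let $\phi\in\Sing(\lambda,\mu)$ be nonzero. The submodule $U(\g)\phi\subset R(\lambda)$ maps onto $L(\mu)$, which is the socle of the dual module $M(\mu)^\vee$. By BGG reciprocity in the parabolic category $\mathcal O$ \cite[9.8]{H}, we have $\Ext^1(L(\nu),M(\mu)^\vee)=0$ unless $\nu>\mu$. Every composition factor $L(\nu)$ of $R(\lambda)$ satisfies $\nu<\lambda$, so none of them satisfies $\nu>\mu$.

Our map therefore extends to a homomorphism $R(\lambda)\to M(\mu)^\vee$ which is nonzero on $\phi$. This homomorphism kills the weight $\mu$ part of $\n R(\lambda)$, because $\mu$ is the highest weight of $M(\mu)^\vee$. Hence $\phi\notin\n R(\lambda)$.
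\end{proof}

\end{document}
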